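\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{rems}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\hat{h}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{A subspace theorem with theta function denominators,
and Diophantine approximation by Somos sequences}
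\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Schmidt's subspace theorem so that denominators of rational
points on abelian varieties can be used in the same way as $S$-units,
although their prime factors are not confined to a finite set. The linear
forms may also depend algebraically on the point, with heights comparable
to that of the solution. By the sigma function solution of the Somos 4 and
Somos 5 recurrences, the theorem applies to the integer sequences $\tau_n$
that they generate. It follows that the theorems of Ridout and Mahler hold
for these sequences. In particular, a real algebraic irrational number has
approximation exponent $1$ with respect to fractions $p/\tau_n$, where
Roth's theorem gives only the upper bound $2$.
\end{abstract}

\section{Introduction}

This paper concerns the arithmetic of integer solutions of the Somos 5
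recurrence
\begin{equation}\label{s5}
\tau_{n+3}\tau_{n-2}=\tilde\alpha\,\tau_{n+2}\tau_{n-1}
+\tilde\beta\,\tau_{n+1}\tau_n ,
\end{equation}
such as the sequence Somos (5),
\begin{equation}\label{somos5}
1,1,1,1,1,2,3,5,11,37,83,274,1217,\ldots ,
\end{equation}
and of the Somos 4 recurrence
\begin{equation}\label{s4}
\tau_{n+2}\tau_{n-2}=\alpha\,\tau_{n+1}\tau_{n-1}+\beta\,\tau_n^2 ,
\end{equation}
which is satisfied by Ward's elliptic divisibility sequences \cite{ward}.
Hone \cite{hone4,hone5} solved both recurrences in terms of the Weierstrass
sigma function. His formulae attach to a solution an elliptic curve $E$
and points $R_n=Q+nP$ on it. In what follows, an \emph{elliptic Somos
sequence} is a sequence of non-zero integers $(\tau_n)_{n\geq0}$ satisfying
(\ref{s5}) or (\ref{s4}) with non-zero rational coefficients, for which
this solution has $E$ non-singular and $P$ of infinite order. For such a
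sequence, $\log|\tau_n|$ has order of magnitude $n^2$
(Proposition \ref{somos}).

Many of the deeper results on linear recurrence sequences come from the
subspace theorem of Schmidt and Schlickewei \cite{schmidt,schl}; see
\cite{recs,cz1,cz2}. It applies because the powers of a fixed number are
$S$-units. The earliest result of this kind follows from Ridout's
extension \cite{ridout} of Roth's theorem \cite{roth}, as in Mahler's work
\cite{mahler} on the fractional parts of $(3/2)^n$.

\begin{theorem}[Ridout, Mahler]\label{rm}
Let $\gamma$ be a real algebraic number and let $\eps>0$. Let $u$ run over
the rational numbers composed of a fixed finite set of primes, with
$|u|\geq1$ and $\gamma u\notin\Z$. Then
$\dist(\gamma u,\Z)>e^{-\eps h(u)}$ with finitely many exceptions, where
$h$ is the logarithmic height.
\end{theorem}

This gives no information about Somos sequences. Indeed, by the
Siegel--Mahler theorem, the primes of any fixed finite set contribute only
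$e^{o(n^2)}$ to the denominator of $R_n$. We shall prove that the
conclusion holds all the same, even for sums of terms taken from several
sequences.

\begin{theorem}\label{approx}
Let $\tau^{(1)},\ldots,\tau^{(k)}$ be elliptic Somos sequences, not
necessarily distinct, and let $b_1,\ldots,b_l\in\Q^\times$. For integers
$n_i\geq0$ and $e_i$, let $u_1,\ldots,u_t$ be the values of $t$ fixed
Laurent monomials at
$$
\tau^{(1)}_{n_1},\ldots,\tau^{(k)}_{n_k},\quad
b_1^{e_1},\ldots,b_l^{e_l},
$$
and put $H=\sum n_i^2+\sum|e_i|$. Let $\gamma_1,\ldots,\gamma_t$ be real
algebraic numbers and let $\eps>0$. Then, for all but finitely many tuples
$(n_i,e_i)$ with $|u_1|,\ldots,|u_t|\geq1$, either
$\sum\gamma_iu_i$ is an integer or
\begin{equation}\label{lower}
\dist(\gamma_1u_1+\cdots+\gamma_tu_t,\,\Z)>e^{-\eps H}.
\end{equation}
\end{theorem}

Here are two consequences of the case $t=1$.

\begin{cor}\label{ridout}
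Let $\tau$ be an elliptic Somos sequence, $\gamma$ a real algebraic
irrational number, and $G\in\Z[X,Y]$ an irreducible form of degree
$\delta\geq2$. For every $\eps>0$, all large $n$ and all $p\in\Z$,
$$
\left|\gamma-\frac{p}{\tau_n}\right|>|\tau_n|^{-1-\eps},\qquad
|G(p,\tau_n)|>|\tau_n|^{\delta-1-\eps}.
$$
\end{cor}

\begin{proof}
The first inequality is (\ref{lower}) for $u_1=\tau_n$. For the second,
split $G$ into linear factors. At $(p,\tau_n)$ all but at most one of them
have size $\gg|\tau_n|$. The remaining one belongs to a real root, and the
first inequality applies to it.
\end{proof}

\begin{cor}\label{residues}
Let $\tau,\tau'$ be elliptic Somos sequences, let $b\geq2$ be an integer,
and let $C,\eps>0$. Let $n$ be large, and let $x=b^e$ with $e\leq Cn^2$ or
$x=\tau'_m$ with $m\leq Cn$. If $|x|\geq|\tau_n|$ and $\tau_n\nmid x$, then
every residue of $x$ modulo $\tau_n$ exceeds $|\tau_n|^{1-\eps}$ in
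absolute value.
\end{cor}

\begin{proof}
Take $u_1=x/\tau_n$ and $\gamma_1=1$.
\end{proof}

\begin{rems}
The exponent $1$ in Corollary \ref{ridout} cannot be lowered, since
$\gamma\tau_n$ is within $1/2$ of an integer. We know of no earlier
improvement on Roth's exponent $2$ for these denominators.

Two earlier results are close to ours. Faltings
\cite[Theorem 2]{faltings} bounded from below the distance from a rational
point of an abelian variety to a fixed subvariety. His theorem does not
allow an additional free unknown, such as $p$. Vojta \cite{vojtamt} and Ru
and Vojta \cite{rv} proved the theorems of Roth and Schmidt with moving
targets, but the targets must have negligible height. Our proof takes the
product theorem and the auxiliary line bundle from \cite{faltings}, which
builds on \cite{vojta}. The geometry of numbers, including Davenport's
lemma, is taken from Schmidt \cite{schmidt}. The use of an ultrapower to
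organize height estimates goes back to Robinson and Roquette \cite{rr}.

The new step is as follows. In Ridout's proof, the monomials of the
auxiliary polynomial have a large common factor because all the
approximations involve the same primes. Here the primes differ. We give
each monomial a coefficient which is a section of its own line bundle on a
power of the abelian variety, chosen to cancel the denominator of that
monomial. Faltings's line bundle makes all these bundles ample at once, at
a negligible cost in height.
\end{rems}

The next section contains the main result, Theorem \ref{main}, which is a
subspace theorem over an arbitrary abelian variety, and derives Theorem
\ref{approx} from it. The third section works out the case of the sequence
(\ref{somos5}).

\section{The general subspace theorem}

Let $K$ be a number field, with absolute values normalized so that
$h(a)=\sum_v\log^+|a|_v$ is the absolute height. Let $S$ be a finite set
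of places containing the archimedean ones, and let $A$ be an abelian
variety over $K$. Line bundles are written additively. Those on powers of
$A$ are rigidified and carry their canonical metrics
\cite[Chapter 9]{bg}. Thus $[s]^*\cL\cong s^2\cL$ is an isometry when
$\cL$ is symmetric. For a divisor $D$ with canonical rational section
$1_D$, put $\lambda_{D,v}=-\log\|1_D\|_v$, so that
$\sum_v\lambda_{D,v}=\hh_D$.

Fix real numbers $H_j\to\infty$ and a sequence $R=(R_j)$ in $A(K)$ with
heights $O(H_j)$. Fix also a non-principal ultrafilter on the set of
indices $j$. Limits, the symbols $o$ and $O$ as $j$ varies, and the words
``almost all $j$'' refer to this ultrafilter. Sequences that agree for
almost all $j$ are identified. Define fields
$\kk\subset\F_0\subset\F$ of sequences in $K$ by
$$
\F=\{(a_j):h(a_j)=O(H_j)\},\qquad \kk=\{(a_j):h(a_j)=o(H_j)\},
$$
$$
\F_0=\text{the algebraic closure of $\kk(R)$ in $\F$}.
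$$
Here $\kk(R)$ is generated by the coordinates of $R$. The field $\kk$ is
itself algebraically closed in $\F$. Set
$$
\ell_v(a)=\lim\frac{\log|a_j|_v}{H_j},\qquad
\hgt(D)=\lim\frac{\hh_D(R_j)}{H_j}.
$$
For every place $v$, archimedean or not, $-\ell_v$ is a real valuation of
$\F$ which is trivial on $\kk$. A family of numbers $\kappa_{j,v}\geq0$ is
\emph{negligible} if $\sum_v\kappa_{j,v}=o(H_j)$.

Let $D_1,\ldots,D_N$ be divisors on $A$ with symmetric classes, whose
supports avoid $R_j$ for almost all $j$. A vector $z\in\F^N$ is
\emph{integral} with respect to them if
\begin{equation}\label{integral}
\log|z_{k,j}|_v\leq\lambda_{D_k,v}(R_j)+\kappa_{j,v}
\qquad(v\notin S,\ 1\leq k\leq N)
\end{equation}
for some negligible family. On an elliptic curve, $D_k=(O)$ allows $z_k$
to have the denominator of $R$, while $D_k=-(O)$ requires $z_k$ to be a
multiple of that denominator.

We first describe the variety on which the proof takes place. Let $\cL$ be
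a symmetric very ample bundle on $A$, and let $\F_1\subset\F_0$ be a
finite extension of $\kk(R)$. Let $X$ be the normalization in $\F_1$ of
the Zariski closure of $R$ over $\kk$, and put $r=\dim X$. Then $X$ is
geometrically integral, has a finite map $\pi$ to $A_\kk$, and has a
generic point $x\in X(\F)$ above $R$. We usually omit $\pi^*$. Choose
sections $a_0,\ldots,a_r$ of $\cL$ on $X$ with no common zero, and put
$\xi_k=a_k/a_0$. For almost all $j$ these data specialize to a
geometrically integral $K$-variety $X_j$ with a point $x_j\in X_j(K)$. It
is finite over $A$, and finite of fixed degree over $\mathbb{P}^r$. The
latter map is \'etale above $\xi(x_j)$.

For a finite place $v$, let $U_v\subset A(\C_v)$ be the kernel of
reduction of the N\'eron model. For archimedean $v$, let $U_v$ be a fixed
small ball about the origin.

\begin{lemma}\label{variety}
\textup{(i)} A regular section over $\kk$, on $X$, of a line bundle from
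$A$ has norm at most $e^{\kappa_{j,v}}$ on $X_j(\C_v)$, with $\kappa$
negligible. Likewise $\max_k\|a_k\|_v\geq e^{-\kappa_{j,v}}$ on
$X_j(\C_v)$.

\textup{(ii)} Let finitely many $g\in\F_1^\times$ and a number $c>0$ be
given. There are a constant $c_0$ and radii $\rho_{j,v}\leq1$ with
\begin{equation}\label{radii}
\sum_v\log(1/\rho_{j,v})\leq c_0H_j
\end{equation}
such that the local inverse of $\xi$ at $x_j$ is analytic on the open
polydisc of radius $\rho_{j,v}$. Its image $\Omega_{j,v}$ lies above
$R_j+U_v$. On $\Omega_{j,v}$ the quantity $|g/g(x_j)-1|_v$ is less than
$1$ for all $v$, and less than $e^{-cH_j}$ for $v\in S$.
\end{lemma}

\begin{proof}
(i) Multiplying by generators of a complementary bundle reduces us to a
section of a multiple of $\cL$. This satisfies a monic homogeneous
equation over the ring generated by $\kk$ and the projective coordinates
of $A$. The coefficients have height $o(H_j)$, which gives the upper
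bound. Each projective coordinate is in turn integral over
$\kk[a_0,\ldots,a_r]$, which gives the lower bound.

(ii) Put $t=\xi-\xi(x_j)$ and $g=g(x_j)(1+w)$. The minimal equation of $g$
over $\kk(\xi)$ can be written as $w=q(t,w)$. Here $q$ is a polynomial of
bounded degree with $q(0,0)=q_w(0,0)=0$, whose coefficients have height
$O(H_j)$. Let $B_v$ be the maximum of $1$ and their $v$-adic absolute
values. The contraction principle gives an analytic solution with
$|w|_v<B_v^{-1}$ for $|t|_v<B_v^{-2}$, up to constant factors at the
archimedean places. Apply this to the given functions and to coordinates
on $X$ and $A$. The image then lies above $R_j+U_v$ at all but a fixed
finite set of places, where a bounded reduction of the radius suffices.
Finally, reduce the radii for $v\in S$ by the factor $e^{-cH_j}$ and use
Schwarz's lemma.
\end{proof}

Up to $M_K$-constants, the norm of a rational section is obtained by
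taking maxima and minima of finitely many $|g|_v$. So in (ii) we can also
arrange that the norms of finitely many given non-zero rational sections
vary on $\Omega_{j,v}$ only by $M_K$-bounded factors.

Both auxiliary constructions below make their choices in the following
order.
\begin{enumerate}
\item Choose an integer $m\geq2$ and finitely many symmetric $\Q$-line
bundles on $A^m$.
\item Choose indices $j_1,\ldots,j_m$ from a suitable set in the
ultrafilter, with $H_{j_1}$ and all ratios $H_{j_{i+1}}/H_{j_i}$ large.
Then choose $W$ large compared with $H_{j_m}$, and put
$s_i=\lfloor(W/H_{j_i})^{1/2}\rfloor$.
\item Let $d\to\infty$ through sufficiently divisible integers, and put
$d_i=ds_i^2$.
\end{enumerate}
We write $o(dW)$ for a quantity whose ratio to $dW$, as $d\to\infty$, has
upper limit in absolute value as small as we please after suitable choices
in step 2. Thus $d_iH_{j_i}=dW+o(dW)$ and $\sum d_i=o(dW)$. Any quantity
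independent of $d$ is $o(dW)$.

Put $Y=\prod X_{j_i}$, $\mathbf{x}=(x_{j_i})$ and
$\Omega_v=\prod\Omega_{j_i,v}$. A superscript $(i)$ denotes pull-back from
the $i$th factor. For a bundle $\cM$ from step 1, let $\cM[d]$ be the
pull-back of $d\cM$ under the finite map
$$
Y\to A^m,\qquad (y_i)\mapsto(s_i\pi(y_i)).
$$
In particular $\cL^{(i)}[d]=d_i\cL^{(i)}$. Following Faltings, define on
$A^m$
$$
\Delta=\sum_{i=2}^m(\mathrm{pr}_i-\mathrm{pr}_1)^*\cL,\qquad
\cB=\cL^{(1)}+\Lambda\Delta ,
$$
where $\Lambda$ is a positive integer. The bundle $\cB$ is very ample. By
the Mordell--Weil theorem, $R_j/\sqrt{H_j}$ has a limit in
$A(K)\otimes\R$. All the vectors $s_iR_{j_i}/\sqrt W$ are close to this
limit. Hence the heights of $\mathbf{x}$ satisfy
\begin{equation}\label{heights}
\hh_{\Delta[d]}(\mathbf{x})=o(dW),\qquad
\hh_{D^{(i)}[d]}(\mathbf{x})=\hgt(D)\,dW+o(dW)
\end{equation}
for symmetric $D$.

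Call a family of sections on $Y$ \emph{small} if their norms on $Y(\C_v)$
are all at most $e^{\kappa_v}$, where $\kappa_v\geq0$ and
$\sum_v\kappa_v=o(dW)$. Small families of elements of $K$ are defined in
the same way.

Sections can be converted into polynomials. Given $\cM$, choose an integer
$c$ such that $c\sum\cL^{(i)}-\cM$ is ample. Take a basis of sections of a
very ample multiple of this bundle, and let $G_l$ be the pull-backs to $Y$
of the powers which are sections of $(c\sum\cL^{(i)}-\cM)[d]$. They form a
small family. At each fixed place, $\max_l\|G_l\|_v\geq e^{-o(dW)}$
everywhere. Fix a basis of $\F_1$ over $\kk(\xi)$ which is regular where
$a_0\neq0$, and let $\omega$ run over the product basis on $Y$. For a
section $f$ of $\cM[d]$, put
\begin{equation}\label{traces}
f_l=\frac{fG_l}{\prod_i(a_0^{(i)})^{cd_i}},\qquad
f_{l,\omega}=\Tr(f_l\,\omega),
\end{equation}
where the trace is taken from $Y$ to $(\mathbb{P}^r)^m$. The
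$f_{l,\omega}$ determine $f$. They are polynomials of degree $O(d_i)$ in
the $i$th block of variables $\xi^{(i)}$. A coefficient of a polynomial is
bounded by its supremum on the unit torus. So Lemma \ref{variety}(i) shows
that small families of sections give small families of coefficients. The
same holds for the norm of $f_l$ down to $(\mathbb{P}^r)^m$.

\begin{lemma}\label{basis}
The space $H^0(Y,\cB[d])$ has a small basis.
\end{lemma}

\begin{proof}
The ring $\bigoplus_dH^0(Y,\cB[d])$ is a finite module over the ring
generated by a fixed basis of $H^0(A^m,\cB)$. Products of monomials in
this basis with finitely many module generators form a small spanning set.
\end{proof}

We use Siegel's lemma \cite{bv} in the following form. Suppose that a
homogeneous linear system over $K$ has a small family of coefficients, a
number of unknowns bounded by a polynomial in $d$, and rank at most half
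that number. Then it has a small non-zero solution.

The \emph{index} of a power series in $m$ blocks of variables is the least
value of $\sum|\nu_i|/d_i$ over its non-zero terms, where $\nu_i$ is the
exponent vector of the $i$th block. At $\mathbf{x}$ we use the variables
$\xi^{(i)}-\xi(x_{j_i})$.

\begin{lemma}\label{index}
A small non-zero section of $\cM[d]$ has index less than $1$ at
$\mathbf{x}$. More generally, let $\zeta\in\F\setminus\F_0$. Let
$\Psi\neq0$ be a polynomial in $T_1,\ldots,T_m$, of degree at most $d_i$
in $T_i$, whose coefficients form a small family of sections of $\cM[d]$.
Then $\Psi$ has index less than $1$ at $(x_{j_i},\zeta_{j_i})_i$.
\end{lemma}

\begin{proof}
We use the following consequence of Faltings's product theorem
\cite{faltings}, in the explicit form of \cite{evertse}. Given $m,r'$ and
$\theta>0$, there is $C$ with the following property. Let $\Phi\neq0$ be a
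polynomial over $K$ in $m$ blocks of $r'$ variables, of degree at most
$\delta_i$ in the $i$th block, where $\delta_i/\delta_{i+1}\geq C$.
Suppose that $\Phi$ has index at least $\theta$, for the weights
$\delta_i$, at a $K$-point $(p_i)$. Then some $p_i$ is a zero of a
non-zero polynomial over $K$ of degree at most $C$ and height at most
$C(h(\Phi)+\delta_1)/\delta_i$. (The theorem provides a proper subvariety
through $p_i$ with such bounds, over an extension of bounded degree. Its
Chow form and a norm to $K$ give the polynomial.)

We prove the second assertion. For the first, omit $\zeta$; when $r=0$
there is then nothing to prove. Choose $l$ with $G_l\neq0$, form $\Psi_l$
as in (\ref{traces}), and let $\Phi$ be its norm. Then $\Phi\neq0$, its
degrees are $O(d_i)$, and $h(\Phi)=o(dW)$. All conjugates of $\Psi_l$ are
regular near the point, so the index of $\Phi$ is at least that of $\Psi$.
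If the latter is at least $1$, then some $(\xi(x_{j_i}),\zeta_{j_i})$ is a
zero of a polynomial of degree at most $C$, whose height is an arbitrarily
small multiple of $H_{j_i}$. Here $C$ is determined by step 1.

However, $\xi_1,\ldots,\xi_r,\zeta$ are algebraically independent over
$\kk$. So there is $\delta>0$ such that, for almost all $j$, no non-zero
polynomial of degree at most $C$ and height at most $\delta H_j$ vanishes
at $(\xi(x_j),\zeta_j)$. Otherwise the polynomials of least height would
give a relation over $\kk$. Choosing the $j_i$ among these indices gives a
contradiction.
\end{proof}

\begin{lemma}\label{liouville}
Let $f$ be a rational section of $\cM[d]$ over $K$ which is analytic on
every $\Omega_v$ and has index less than $1$ at $\mathbf{x}$. Then
\begin{equation}\label{fund}
\hh_{\cM[d]}(\mathbf{x})+\sum_v\log\sup_{\Omega_v}\|f\|_v
\geq-c_0\,dW-o(dW).
\end{equation}
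\end{lemma}

\begin{proof}
A non-zero Taylor coefficient of least index, with exponent $\nu$ say, is
an element $w$ of the fibre of $\cM[d]$ at $\mathbf{x}$. It does not
depend on the frame. By the product formula,
$\sum_v\log\|w\|_v=-\hh_{\cM[d]}(\mathbf{x})$.

At a finite place, the bundle has a frame of constant norm on $\Omega_v$.
Indeed, after translation to the origin, the canonical metric on the
identity component of the N\'eron model is a constant multiple of a model
metric. At an archimedean place, the Appell--Humbert description gives a
frame whose log-norm is a Hermitian form centred at the point. It varies
by $O(\sum d_i)=o(dW)$ on $\Omega_v$. Now apply Cauchy's inequality at
every place. By (\ref{radii}) the radii contribute at most
$c_0\sum|\nu_i|H_{j_i}\leq c_0dW$.
\end{proof}

The first construction adapts the proof of Faltings's approximation
theorem to targets and ambient varieties that move.

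\begin{prop}\label{trivial}
For every place $v$ and every $a\in\F_0^\times$ we have $\ell_v(a)=0$.
\end{prop}

\begin{proof}
Otherwise $\ell_v$ is non-trivial on $\F_1=\kk(R)$, and its centre is a
proper subvariety of $X$. Replace $\cL$ by a multiple, and choose the
$a_k$ so that $a_1$ vanishes on the centre and $a_0$ does not. Then all
$\ell_v(\xi_k)\leq0$, and $\ell_v(\xi_1)<-\eta$ for some $\eta>0$. Apply
Lemma \ref{variety}(ii) to the $\xi_k$ and to the dual of the chosen basis
of $\F_1$ over $\kk(\xi)$. Take $m=r+1$, and choose $\sigma$ with
$\eta\sigma>\hgt(\cL)+c_0$.

We seek a section $f\neq0$ of $\cB[d]$ such that every monomial of every
$f_{l,\omega}$ satisfies
\begin{equation}\label{vanish}
\sum_i\nu_i/d_i\geq\sigma ,
\end{equation}
where $\nu_i$ is the exponent of $\xi_1^{(i)}$. Let $I$ be the ideal sheaf
generated by the products $\prod(a_1^{(i)})^{\nu_i}$ satisfying
(\ref{vanish}). Sections vanishing modulo $I$ meet our conditions. Let
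$Z\subset Y$ be the product of the divisors $a_1^{(i)}=0$. The sheaf
$\mathcal{O}_Y/I$ is filtered by the bundles $-\sum\nu_i\cL^{(i)}$ on $Z$,
with $\nu$ violating (\ref{vanish}). As $\cL$ is globally generated, the
rank of our conditions is at most
$$
h^0(Z,\cB[d])\prod_i(\sigma d_i+1)\leq
C_1\Lambda^{(r-1)m}\,d^{rm}\prod_is_i^{2r}
$$
for large $d$. Here we have bounded $\cB$ by a constant times
$\Lambda\sum\cL^{(i)}$ in the nef order.

For a lower bound on $h^0(Y,\cB[d])$, expand the top intersection number
and keep only the term containing $\cL^{(1)}$ and each
$(\mathrm{pr}_i-\mathrm{pr}_1)^*\cL$ exactly $r$ times. The factors
$\cL^{(1)}$ fix the first coordinate, after which the other factors are
translates of $s_i^2\cL^{(i)}$. Thus
$$
h^0(Y,\cB[d])\geq C_2\Lambda^{r(m-1)}\,d^{rm}\prod_is_i^{2r}.
$$
The constants $C_1,C_2>0$ do not depend on $\Lambda$ or on step 2. The
ratio of the two bounds is $O(1/\Lambda)$. For large $\Lambda$, Lemma
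\ref{basis} and Siegel's lemma therefore give a small solution $f\neq0$.

Write $f_l=\sum_\omega f_{l,\omega}\,\omega^\vee$ in the dual basis. The
$\omega^\vee$ are bounded on $\Omega_v$ independently of $d$, so
(\ref{vanish}) gives
$$
\log\sup_{\Omega_v}\|f\|_v\leq-\eta\sigma\,dW+o(dW).
$$
At the other places we use only that $f$ is small. Lemmas \ref{index} and
\ref{liouville}, with (\ref{heights}), now give
$\hgt(\cL)-\eta\sigma\geq-c_0$, a contradiction.
\end{proof}

It follows that $\log\|b(x_j)\|_v=o(H_j)$ at each fixed place, for every
non-zero rational section $b$ over $\kk$, on $X$, of a bundle from $A$. In
particular
\begin{equation}\label{outside}
\lim\frac1{H_j}\sum_{v\notin S}\lambda_{D_k,v}(R_j)=\hgt(D_k).
\end{equation}

For each $v\in S$, let $L_{v,1},\ldots,L_{v,N}$ be linearly independent
linear forms in $N$ variables with coefficients in $\F_0$. The second
construction is the heart of the proof.

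\begin{prop}\label{hyperplane}
Let $c_{v,k}$ be real numbers with
\begin{equation}\label{negative}
\sum_{v\in S}\sum_kc_{v,k}+\sum_k\hgt(D_k)<0.
\end{equation}
Suppose that a hyperplane $V\subset\F^N$ is spanned by integral vectors
$g_1,\ldots,g_{N-1}$ such that $\ell_v(L_{v,k}g_l)\leq c_{v,k}$ for all
$v\in S$ and all $k,l$. Then $V$ is defined over $\F_0$.
\end{prop}

\begin{proof}
Suppose not. After renumbering, $V$ has the equation
$$
Z_1-\zeta Z_2-\zeta_3Z_3-\cdots-\zeta_NZ_N=0,\qquad\zeta\notin\F_0 .
$$
Let $\F_1$ contain the coefficients of the forms. Take $\cL$ such that all
$\cL\pm ND_k$ are ample. Choose a non-zero section $b$ of some $c\cL$ on
$X$ which makes regular each $1_{D_k}$, and also its product with any
entry of the inverse of any of the matrices $L_v$.

Choose the polydiscs so that $\|b\|_v$ and $\|1_{D_k}\|_v$ vary only by
$M_K$-bounded factors. For $v\in S$, let the coefficients of the forms
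vary so little that
\begin{equation}\label{stable}
\log|L_{v,k}(y)\,g_{l,j}|_v\leq c_{v,k}H_j+o(H_j)
\qquad(y\in\Omega_{j,v}).
\end{equation}
This fixes $c_0$.

Fix a small rational $\eps>0$. Consider arrays $J=(J_{ik})$ of
non-negative integers with $\sum_kJ_{ik}=d_i$. Call $J$ \emph{balanced} if
$$
\Big|\sum_i\frac{J_{ik}}{d_i}-\frac mN\Big|\leq\eps m
\qquad(1\leq k\leq N).
$$
By Hoeffding's inequality, the proportion of unbalanced arrays is at most
$2Ne^{-2\eps^2m}$.

\emph{The line bundles.} Let $\delta=(\delta_{ik})$ run over the compact
set defined by $|\delta_{ik}|\leq1$ and $|\sum_i\delta_{ik}|\leq\eps m$.
Put
$$
\cQ(\delta)=\sum_{i,k}\delta_{ik}D_k^{(i)}+\eps m\,\cL^{(1)}
+\Lambda_0\Delta .
$$
By the choice of $\cL$, the Hermitian form of this class is positive
definite on the diagonal of $A^m$. The form of $\Delta$ is semipositive,
and its kernel is exactly the diagonal. By compactness we can choose
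$\Lambda_0$, depending on $m$ and $\eps$, such that every $\cQ(\delta)$ is
ample. Set
$$
\cM=\frac1N\sum_{i,k}D_k^{(i)}+\eps m\,\cL^{(1)}+\Lambda_0\Delta+\cB,
\qquad
\cM_J=\cM[d]-\sum_{i,k}J_{ik}D_k^{(i)} .
$$

We claim that the bundles $\cM_J-\cB[d]$, for balanced $J$, have non-zero
sections $\phi_J$ on $Y$ forming a small family. Put
$\delta_{ik}=1/N-J_{ik}/d_i$, and round each $J_{ik}$ to a multiple of
$s_i^2$. This writes $\cM_J-\cB[d]$ as the sum of two bundles. One belongs
to a finite set of globally generated bundles independent of $d$. The
other is the pull-back of an integral combination $\cQ_J$ of $\Delta$, the
$\cL^{(i)}$ and the $D_k^{(i)}$, at distance $O(1)$ from $d\cQ(\delta)$.

Cover the compact set of all $\cQ(\delta)$ by the interiors of finitely
many simplicial cones with very ample generators. For large $d$, the
bundle $\cQ_J$ is a combination of such generators with large integer
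coefficients, plus a remainder from a finite set. A fixed number of
generators makes the remainder very ample. So $\cQ_J$ is a sum of $O(d)$
members of a finite set of very ample bundles, determined by step 1.
Products of sections from fixed bases of these bundles prove the claim.

\emph{The auxiliary polynomial.} Consider
$$
F=\sum_{J\ \mathrm{balanced}}f_J\,\phi_J
\prod_{i,k}\big(1_{D_k}^{(i)}Z_{ik}\big)^{J_{ik}},
\qquad f_J\in H^0(Y,\cB[d]).
$$
Its coefficients are rational sections of $\cM[d]$. For $v\in S$, rewrite
it as
$$
F=\sum_JF_{v,J}\prod_{i,k}L_{v,k}^{(i)}(Z_i)^{J_{ik}},
$$
and require that $F_{v,J}=0$ for all unbalanced $J$. Multiplying by
$\prod(b^{(i)})^{d_i}$ turns the coefficients in each of these expansions
into regular sections of $\cT[d]$, where $\cT=\cM+c\sum\cL^{(i)}$. By
Lemma \ref{variety}(i), these sections are small when the $f_J$ are small.
Expand the $f_J$ in a small basis. Then (\ref{traces}) expresses our
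requirement as a linear system with small coefficients. Its rank is at
most $|S|\,h^0(Y,\cT[d])$ times the number of unbalanced arrays.

Since $\cL^{(i)}\leq2\cL^{(1)}+2\Delta$, the class
$$
c_1m\,\cL^{(1)}+(\Lambda+\Lambda_1)\Delta-\cT
$$
is ample for some $c_1\geq1$ independent of $m$, and some $\Lambda_1$
independent of $\Lambda$. On $Y$, the top intersection number of
$p\cL^{(1)}+q\Delta$ is a form of degree $rm$ in $p,q$ with non-negative
coefficients. Its degree in $p$ is at most $r$, the dimension of the first
factor. Therefore
$$
\limsup_{d\to\infty}\frac{h^0(Y,\cT[d])}{h^0(Y,\cB[d])}
\leq(c_1m)^r\Big(1+\frac{\Lambda_1}{\Lambda}\Big)^{rm}\leq2(c_1m)^r,
$$
if $\Lambda$ is large in terms of $m$ and $\eps$. This bound is polynomial
in $m$, whereas the proportion of unbalanced arrays is exponentially
small. For large $m$, Siegel's lemma thus gives a solution $F\neq0$ with
small $f_J$.

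\emph{Non-vanishing.} Let $\mathbf{e}=(1,0,\ldots,0)$ and substitute
\begin{equation}\label{subst}
Z_i=T_{i0}\,\mathbf{e}+\sum_{l=1}^{N-1}T_{il}\,g_{l,j_i}.
\end{equation}
Then $T_{i0}$ is the linear form defining $V_{j_i}$. We claim that the
index of $F$ is less than $1$ when only the local variables at
$\mathbf{x}$ and the $T_{i0}$ are counted.

This index can equally be computed in the coordinates
$T_{i0},Z_{i2},\ldots,Z_{iN}$. Take the coefficient of the
lexicographically least monomial in the $Z_{ik}$, $k\geq3$, that occurs in
$F$. It is the same in these coordinates as in the original ones, with
$T_{i0}=Z_{i1}-\zeta_{j_i}Z_{i2}$. Its index is at least that of $F$. Put
$Z_{i2}=1$ and multiply by $\prod(b^{(i)})^{d_i}$. The result is a
polynomial to which Lemma \ref{index} applies, and the claim follows.

So, after the substitution (\ref{subst}), some monomial in the $T_{il}$
has a coefficient $f$ of index less than $1$ at $\mathbf{x}$, and the
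exponents $\nu_i$ of $T_{i0}$ in this monomial satisfy
$\sum\nu_i/d_i<1$.

\emph{The estimate.} The implied constants below are independent of $\eps$
and $m$. The factors coming from $\mathbf{e}$ contribute
$O(\sum\nu_iH_{j_i})=O(dW)$ in total. For $v\notin S$, use the original
expansion of $F$. Integrality says that $\|g_{l,k}1_{D_k}\|_v\leq1$ up to
a negligible family, so
$$
\sum_{v\notin S}\log\sup_{\Omega_v}\|f\|_v\leq O(dW).
$$
For $v\in S$, use the expansion in the forms $L_{v,k}$. Proposition
\ref{trivial}, applied to $b$, gives $\|F_{v,J}\|_v\leq e^{o(dW)}$ on
$\Omega_v$. Only balanced arrays occur, so (\ref{stable}) yields
$$
\log\sup_{\Omega_v}\|f\|_v\leq
\Big(\frac mN\sum_kc_{v,k}+O(\eps m+1)\Big)dW .
$$
Finally, (\ref{heights}) gives
$$
\hh_{\cM[d]}(\mathbf{x})=
\Big(\frac mN\sum_k\hgt(D_k)+O(\eps m+1)\Big)dW .
$$
Insert these three estimates into (\ref{fund}). The left side of
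(\ref{negative}) is then at least $-O(\eps+1/m)$, which is false for small
$\eps$ and large $m$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $A$ be an abelian variety over a number field $K$, and let $R$, $S$
and $D_1,\ldots,D_N$ be as above. For $v\in S$, let
$L_{v,1},\ldots,L_{v,N}$ be linearly independent linear forms over $\F_0$.
Let $z\in\F^N$ satisfy (\ref{integral}), and suppose that its coordinates
are linearly independent over $\F_0$. Then
\begin{equation}\label{subspace}
\sum_{v\in S}\sum_{k=1}^N\ell_v(L_{v,k}z)+\sum_{k=1}^N\hgt(D_k)\geq0 .
\end{equation}
Equivalently, for every $\eps>0$ and almost all $j$,
$$
\prod_{v\in S}\prod_{k=1}^N|(L_{v,k}z)_j|_v\geq
\exp\Big(-\sum_{k=1}^N\hh_{D_k}(R_j)-\eps H_j\Big).
$$
\end{theorem}

\begin{proof}
Put $c_{v,k}=\ell_v(L_{v,k}z)$, and suppose that the left side $\Sigma$ of
(\ref{subspace}) is negative. For each $j$ consider the adelic convex body
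defined by $|L_{v,k}g|_v\leq|L_{v,k}z|_v$ for $v\in S$, and by
(\ref{integral}) elsewhere. It contains $z_j$. Let
$\mu_1\leq\cdots\leq\mu_N$ be the limits of the logarithms of its
successive minima, divided by $H_j$. The product formula bounds $\mu_1$
from below. Minkowski's second theorem in adelic form \cite{bv}, together
with (\ref{outside}) and Proposition \ref{trivial} for $\det L_v$, gives
\begin{equation}\label{mink}
\mu_1+\cdots+\mu_N+\Sigma=0 .
\end{equation}
Take independent vectors realizing the minima, fix $v_0\in S$, and rescale
them by $S$-units. We obtain integral vectors $g_1,\ldots,g_N\in\F^N$ with
\begin{equation}\label{minima}
\ell_v(L_{v,k}g_l)\leq
\begin{cases}c_{v,k}+\mu_l,&v=v_0,\\ c_{v,k},&v\neq v_0.\end{cases}
\end{equation}
We have $\mu_1\leq0<\mu_N$. Define $q$ by $\mu_q\leq0<\mu_{q+1}$. Then $z$
lies in the span of $g_1,\ldots,g_q$. It suffices to prove that this span
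is defined over $\F_0$.

Pass to the exterior power of degree $N-q$. The divisors, the $c_{v,k}$
and the $\mu_l$ are replaced by their sums over subsets of size $N-q$.
Integrality, (\ref{mink}) and (\ref{minima}) persist. The largest of the
new $\mu_l$ belongs to $g_{q+1}\wedge\cdots\wedge g_N$ alone. The other
exterior products span the hyperplane annihilated by
$g_1\wedge\cdots\wedge g_q$. Changing notation, we must therefore show
that (\ref{mink}), (\ref{minima}) and $\mu_{N-1}<\mu_N$ force $V_{N-1}$ to
be defined over $\F_0$, where $V_l$ is the span of $g_1,\ldots,g_l$.

We use Davenport's argument. Write
$M_k(g)=\ell_{v_0}(L_{v_0,k}g)-c_{v_0,k}$. For $l=N,N-1,\ldots,2$ in turn,
the first $l$ forms at $v_0$ satisfy a linear relation on $V_{l-1}$. Put
last among them a form whose weighted coefficient is largest. After these
renumberings,
\begin{equation}\label{dominate}
\max_kM_k=\max_{k<l}M_k\quad\text{on }V_{l-1}.
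\end{equation}
We now modify the $g_l$ successively so that
\begin{equation}\label{dav}
M_k(g_l)\leq\min(\mu_k,\mu_l).
\end{equation}
This holds for $l=1$. Suppose that it holds below $l$. By
(\ref{dominate}), the first $l-1$ forms are independent on $V_{l-1}$. So
there is $w=\sum_{i<l}w_ig_i$ such that they all vanish at $g_l+w$. By
(\ref{dominate}) again, $M_k(w)\leq\mu_l$ for all $k$.

The $S$-integers are cocompact in $\prod_{v\in S}K_v$. Hence there are
sequences $w_i'$ of $S$-integers with $\ell_{v_0}(w_i'-w_i)\leq0$, and
$\ell_v(w_i')\leq0$ for the other $v\in S$. Replace $g_l$ by
$g_l+\sum w_i'g_i$. This achieves (\ref{dav}), and it preserves
integrality, the spaces $V_l$ and the bounds at the other places.

The vectors $g_1,\ldots,g_{N-1}$ now satisfy the bounds of Proposition
\ref{hyperplane}, with $c_{v_0,k}$ increased by $\min(\mu_k,\mu_{N-1})$.
By (\ref{mink}), the left side of (\ref{negative}) equals
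$\mu_{N-1}-\mu_N<0$. So $V_{N-1}$ is defined over $\F_0$, as required.
\end{proof}

\begin{rems}
When $A=0$ we have $\F_0=\kk$, and the theorem is a form of the subspace
theorem with moving targets \cite{rv}. In general the coefficients of the
forms may have height of the same order as $z$. By (\ref{outside}), the
term $\hgt(D_k)$ is exactly what would appear if the primes at which $R_j$
meets $D_k$ could be added to $S$.
\end{rems}

Say that $u\in\F^\times$ is of \emph{theta type} if there is a divisor $D$
of symmetric class, avoiding $R$, such that
$\log|u_j|_v=\lambda_{D,v}(R_j)$ for $v\notin S$, up to a negligible
family. These elements form a group containing the sequences of $S$-units
in $\F$. By the product formula and (\ref{outside}),
\begin{equation}\label{unit}
\sum_{v\in S}\ell_v(u)+\hgt(D)=0.
\end{equation}

\begin{cor}\label{integers}
Let $K\subset\C$ be Galois over $\Q$. Let $u_1,\ldots,u_t$ be sequences of
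rational numbers of theta type with $|u_{i,j}|\geq1$, let
$\gamma_i\in\kk$, and let $p$ be a sequence of rational integers. Then
$y=\sum\gamma_iu_i-p$ is either zero or satisfies
$\lim H_j^{-1}\log|y_j|\geq0$.
\end{cor}

\begin{proof}
Suppose that $y\neq0$ and that the limit is negative. Then $p\in\F$. For
each archimedean place $v$, conjugating the $\gamma_i$ suitably gives a
combination $y_v=\sum\gamma_{v,i}u_i-p$ with $\gamma_{v,i}\in\kk$ and
$\ell_v(y_v)<0$. At the place $v_0$ of the given embedding, take
$y_{v_0}=y$. Renumber so that $u_1,\ldots,u_q$ form a basis of the
$\F_0$-span of the $u_i$.

If $p$ is not in this span, apply Theorem \ref{main} to
$(u_1,\ldots,u_q,p)$, with divisor $0$ for $p$. Use the coordinate forms,
except that $p$ is replaced by $y_v$ at the archimedean places. By
(\ref{unit}), the left side of (\ref{subspace}) is negative, which is
impossible.

Hence $y=\sum_{i\leq q}\gamma_i'u_i$ with $\gamma_i'\in\F_0$, and say
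$\gamma_1'\neq0$. Apply the theorem to $(u_1,\ldots,u_q)$ with the
coordinate forms, except that $u_1$ is replaced by $y$ at $v_0$. This
gives $\ell_{v_0}(y)\geq\ell_{v_0}(u_1)\geq0$, a contradiction.
\end{proof}

The sigma function solution shows that Somos sequences are of theta type.

\begin{prop}\label{somos}
Let $\tau$ be an elliptic Somos sequence. There are a number field $K$,
over which $E,P,Q$ are defined, and a finite set $S$, such that
$$
\log|\tau_n|_v=-\lambda_{(O),v}(Q+nP)\qquad(v\notin S,\ n\geq2).
$$
Moreover $n^2\ll\log|\tau_n|\ll n^2$ for large $n$.
\end{prop}

\begin{proof}
Let $\mathsf{x}$ be the first Weierstrass coordinate. By Proposition 2.1
of \cite{hone5} and the proof of Proposition 2.8 there,
\begin{equation}\label{xcoord}
\frac{\tau_{n+i}\tau_{n-i}}{\tau_n^2}=\mathsf{x}(iP)-\mathsf{x}(Q+nP),
\end{equation}
with $i=1$ for Somos 4 and $i=2$ for Somos 5. The formulae given there
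show that $E,P,Q$ are algebraic.

Enlarge $S$ so that, outside it, the equation of $E$ has good reduction,
$\mathsf{x}(iP)$ is integral, and the coefficients and initial values are
units. Let $v\notin S$. Among any five consecutive terms of a Somos 5
sequence, at most one is a non-unit at $v$. Indeed, if exactly one of the
four terms on the right of (\ref{s5}) is a non-unit, then that side is a
unit, and hence so is $\tau_{n+3}$. The assertion follows by induction.
The same argument works for four consecutive terms of a Somos 4 sequence.
Thus (\ref{xcoord}) gives
$-\log|\tau_n|_v=\frac12\log^+|\mathsf{x}(R_n)|_v$. This equals
$\lambda_{(O),v}(R_n)$, after a further enlargement of $S$.

The upper bound for $\log|\tau_n|$ follows from the sigma function
formulae \cite[Theorems 1.1 and 2.9]{hone5}, since
$\log|\sigma(z)|\leq C(1+|z|^2)$. As $\tau_n$ is an integer, the lower
bound follows from (\ref{outside}) and $\hh_{(O)}(P)>0$.
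\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
Suppose that there are infinitely many exceptional tuples. Index them by
$j$, and let $H_j$ be their values of $H$. Let $A$ be the product of the
$k$ elliptic curves, and let $R_j$ be the corresponding tuple of points.
Take $K$ Galois and containing the $\gamma_i$, and let $S$ also contain
the primes occurring in the $b_i$. By Proposition \ref{somos}, all the
$u_i$ belong to $\F$ and are of theta type. Corollary \ref{integers}, with
$p$ the nearest integer, gives a contradiction.
\end{proof}

Moving coefficients give an analogue of Pourchet's theorem on the
continued fractions of powers of a rational number (see \cite{cz2}).

\begin{cor}\label{cf}
Let $\tau,\tau'$ be elliptic Somos sequences, and fix $\delta>0$ and an
integer $l$. There are only finitely many pairs $(m,n)$ for which
$|\tau'_m/\tau_n|$ is at least $1$, has reduced denominator greater than
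$e^{\delta(m^2+n^2)}$, and has a continued fraction of length at most $l$.
\end{cor}

\begin{proof}
Take an infinite sequence of such pairs, with $H=m^2+n^2$ and
$u=|\tau'_m/\tau_n|$. Let $p_i/q_i$ be the last convergent for which
$q_i\in\kk$. It is not the final convergent, so
$0<|q_iu-p_i|\leq1/q_{i+1}\leq e^{-cH}$ for some $c>0$. This contradicts
Corollary \ref{integers} with $\gamma_1=q_i$.
\end{proof}

\section{Example: Somos (5)}

For the sequence (\ref{somos5}), indexed from $n=0$, the data computed in
\cite{hone5} are
$$
E:\ y^2=4x^3-\frac{121}{12}x+\frac{845}{216},\qquad
Q=\Big(-\frac{19}{12},2\Big),\qquad P=\Big(\frac{29}{12},6\Big),
$$
and $\log\tau_n\sim0.0716\ldots\,n^2$. The tangent at $P$ has slope $5$,
so $\mathsf{x}(2P)=17/12$, and (\ref{xcoord}) becomes
$$
\mathsf{x}(Q+nP)=\frac{17}{12}-\frac{\tau_{n+2}\tau_{n-2}}{\tau_n^2}.
$$
Apart from the primes $2$ and $3$, the denominator on the left is exactly
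$\tau_n^2$.

Fix $\eps>0$. For all large $n$ and all integers $p$, Corollary
\ref{ridout} gives
$$
\dist(\tau_n\sqrt2,\Z)>\tau_n^{-\eps},\qquad
|p^2-2\tau_n^2|>\tau_n^{1-\eps},\qquad
|p^3-2\tau_n^3|>\tau_n^{2-\eps}.
$$
Each of these fails infinitely often, for small $\eps$, if $\tau_n$ is
replaced by an arbitrary integer. The second fails because of Pell's
equation.

Consecutive terms are coprime. So Corollary \ref{residues} shows that the
remainder of $\tau_{n+1}$ on division by $\tau_n$ eventually exceeds
$\tau_n^{1-\eps}$. Corollary \ref{cf} shows that the number of steps in
Euclid's algorithm for this pair tends to infinity. Finally, Theorem
\ref{approx} with $t=2$ gives
$$
\dist(\tau_m\sqrt2+\tau_n\sqrt3,\,\Z)>(\tau_m\tau_n)^{-\eps}
$$
for all but finitely many pairs $(m,n)$.

\section{Conclusions}

The sigma function solution identifies the terms of a Somos 4 or Somos 5
sequence with denominators of points on an elliptic curve. Theorem
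\ref{main} shows that such denominators enter the subspace theorem just as
$S$-units do. The price is that the exceptional linear relations have
coefficients in $\F_0$, and need not be constant. Some price of this kind
is unavoidable, because (\ref{xcoord}) is such a relation. It should now
be possible to transfer other arguments for linear recurrences, such as
those of \cite{cz1,cz2}, to bilinear ones.

Since the abelian variety is arbitrary, the theorem also covers
denominators attached to theta divisors of higher genus. To apply it to
the genus two solution of Somos 6 \cite{fh} one needs the analogue of
Proposition \ref{somos}, which we have not worked out. We have also not
shown that the exceptional relations can be drawn from a finite list
defined over the function field of $A$. Like Roth's theorem, all the
results above are ineffective.

\begin{thebibliography}{99}

\bibitem{bg} E. Bombieri and W. Gubler, \emph{Heights in Diophantine
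Geometry}, Cambridge University Press, 2006.

\bibitem{bv} E. Bombieri and J. Vaaler, \emph{On Siegel's lemma}, Invent.
Math. \textbf{73} (1983), 11--32.

\bibitem{cz1} P. Corvaja and U. Zannier, \emph{Diophantine equations with
power sums and universal Hilbert sets}, Indag. Math. \textbf{9} (1998),
317--332.

\bibitem{cz2} P. Corvaja and U. Zannier, \emph{On the rational
approximations to the powers of an algebraic number: solution of two
problems of Mahler and Mend\`es France}, Acta Math. \textbf{193} (2004),
175--191.

\bibitem{recs} G. Everest, A. van der Poorten, I. Shparlinski and T. Ward,
\emph{Recurrence Sequences}, American Mathematical Society, 2003.

\bibitem{evertse} J.-H. Evertse, \emph{An explicit version of Faltings'
Product Theorem and an improvement of Roth's lemma}, Acta Arith.
\textbf{73} (1995), 215--248.

\bibitem{faltings} G. Faltings, \emph{Diophantine approximation on abelian
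varieties}, Ann. of Math. \textbf{133} (1991), 549--576.

\bibitem{fh} Yu.N. Fedorov and A.N.W. Hone, \emph{Sigma-function solution
to the general Somos-6 recurrence via hyperelliptic Prym varieties},
J. Integrable Syst. \textbf{1} (2016), xyw012.

\bibitem{hone4} A.N.W. Hone, \emph{Elliptic curves and quadratic
recurrence sequences}, Bull. London Math. Soc. \textbf{37} (2005),
161--171.

\bibitem{hone5} A.N.W. Hone, \emph{Sigma function solution of the initial
value problem for Somos 5 sequences}, Trans. Amer. Math. Soc.
\textbf{359} (2007), 5019--5034.

\bibitem{mahler} K. Mahler, \emph{On the fractional parts of the powers of
a rational number (II)}, Mathematika \textbf{4} (1957), 122--124.

\bibitem{ridout} D. Ridout, \emph{Rational approximations to algebraic
numbers}, Mathematika \textbf{4} (1957), 125--131.

\bibitem{rr} A. Robinson and P. Roquette, \emph{On the finiteness theorem
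of Siegel and Mahler concerning Diophantine equations}, J. Number Theory
\textbf{7} (1975), 121--176.

\bibitem{roth} K.F. Roth, \emph{Rational approximations to algebraic
numbers}, Mathematika \textbf{2} (1955), 1--20.

\bibitem{rv} M. Ru and P. Vojta, \emph{Schmidt's subspace theorem with
moving targets}, Invent. Math. \textbf{127} (1997), 51--65.

\bibitem{schl} H.P. Schlickewei, \emph{The $\mathfrak p$-adic
Thue--Siegel--Roth--Schmidt theorem}, Arch. Math. \textbf{29} (1977),
267--270.

\bibitem{schmidt} W.M. Schmidt, \emph{Diophantine Approximation}, Lecture
Notes in Mathematics 785, Springer, 1980.

\bibitem{vojta} P. Vojta, \emph{Siegel's theorem in the compact case},
Ann. of Math. \textbf{133} (1991), 509--548.

\bibitem{vojtamt} P. Vojta, \emph{Roth's theorem with moving targets},
Amer. J. Math. \textbf{118} (1996), 989--996.

\bibitem{ward} M. Ward, \emph{Memoir on elliptic divisibility sequences},
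Amer. J. Math. \textbf{70} (1948), 31--74.

\end{thebibliography}

\end{document}
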